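\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Prescribed attracting components]{Automorphisms of $\C^d$ with prescribed attracting Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An invariant Fatou component of an automorphism of $\C^d$ is {\sl attracting} if all of its orbits converge to one fixed point. Such a component is a Runge domain. We prove that, up to a factor $\C^4$, there is no other restriction: for every Runge domain $D\subset\C^m$, some automorphism of $\C^{m+4}$ has an attracting Fatou component biholomorphic to $D\times\C^4$. It follows that the homotopy type of every connected manifold occurs, and that the Kobayashi metric need not vanish. In every dimension $d\geq2$ we also find attracting components that are not products of copies of $\C$ and $\C^*$.
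\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

The basin of an attracting fixed point of an automorphism of $\C^d$ is biholomorphic to $\C^d$. When the orbits in a Fatou component converge to a point on its boundary, the component can be different, but the examples identified so far are all products of copies of $\C$ and $\C^*$. Reppekus \cite{Rep} asked whether this is always so, whether other homotopy types can occur, and whether the Kobayashi metric must vanish.

The aim of this paper is to determine, up to affine factors, which complex manifolds arise.

\begin{definition}
A Fatou component $\Omega$ of an automorphism $F$ of $\C^d$ is {\sl attracting} if $F(\Omega)=\Omega$ and the iterates $F^{\circ n}$ converge on $\Omega$ to a constant in $\C^d$. It is {\sl non-recurrent} if this constant lies in $\partial\Omega$. A domain $D\subset\C^m$ is {\sl Runge} if it contains the polynomial hull of each of its compact subsets.
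\end{definition}

Runge domains in this sense are pseudoconvex. Ueda \cite{U} observed that attracting components are Runge. We prove a converse.

\begin{theorem}\label{main}
For every Runge domain $D\subset\C^m$ there is an automorphism of $\C^{m+4}$ with a non-recurrent attracting Fatou component biholomorphic to $D\times\C^4$.
\end{theorem}

Taking for $D$ a ball, we obtain an attracting component with non-constant bounded holomorphic functions. Letting $D$ vary gives the following classification.

\begin{corollary}\label{cor}
\
\begin{enumerate}
\item Let $X$ be a connected complex manifold. Then $X\times\C^r$ is biholomorphic to an attracting Fatou component for some $r\geq0$ if and only if it is biholomorphic to a Runge domain for some $r\geq 0$.
\item The homotopy types of attracting Fatou components are exactly those of the connected, countable, finite dimensional CW complexes.
\item Every countable group is the fundamental group of an attracting Fatou component in $\C^9$.
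\end{enumerate}
\end{corollary}

The idea of the proof comes from the work of Boc Thaler, Bracci and Peters \cite{BBP} on parabolic cylinders. Their maps are parabolic in one variable and rotate the other by a factor $\lambda$. A term of degree $p$ in the rotating variable contributes, along an orbit, a sum $\sum_n\lambda^{pn}\beta_n$ with $\beta_n$ slowly varying. Summation by parts bounds this sum at the cost of a divisor $\lambda^p-1$. For Diophantine $\lambda$ the resulting series converge for all values of the rotating variable, and the cylinder is a full copy of $\C^2$.

We use the same sums with a Liouville rotation, chosen so that they stay under control exactly over $D$. For orbits that decay like a power of $n$, terms of high degree are absolutely summable and the divisors have no effect. We therefore need orbits that decay like $1/\log n$. These are supplied by the explicit example of \cite{BBP} at the parameter $\lambda=1$, which is excluded there.

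Theorem \ref{main} needs at least five variables. A simpler construction covers the remaining dimensions.

\begin{theorem}\label{milnor}
Let $P\not\equiv0$ be a weighted homogeneous polynomial on $\C^d$, $d\geq2$, with positive weights and positive degree. Let $M$ be a connected component of $\{P=1\}$. Then some automorphism of $\C^d$ has a non-recurrent attracting Fatou component biholomorphic to $\C\times M$.
\end{theorem}

For $k\geq3$ the curve $\{x_1^2+x_2^k=1\}$ is hyperbolic, and its fundamental group is free of rank $k-1$. So in every dimension $d\geq2$ there are attracting components with non-abelian fundamental group and non-zero Kobayashi metric. In particular $\C^2$ and $\C\times\C^*$ are not the only possibilities in dimension two, a question that is mentioned but not studied in \cite{BBP}.

\subsection{Fatou components in several variables}

The Fatou set of $F$ is the largest open set on which the iterates are locally a normal family, divergence to infinity being allowed. Its connected components are the Fatou components. An attracting component that contains its limit point is the basin of an attracting fixed point, and is biholomorphic to $\C^d$ \cite{PVW,RR}. Only the non-recurrent case is therefore in question.

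Wandering components are known to be flexible; for instance the ball is one \cite{B}. The approximation arguments behind such examples use the fact that the images of the component are pairwise disjoint, and they do not apply here.

\subsection{Attracting components of polynomial automorphisms}

For polynomial automorphisms of $\C^2$, a non-recurrent attracting component is a semi-parabolic basin \cite{LP}, and it is biholomorphic to $\C^2$ \cite{U}. The automorphisms in this paper are transcendental.

\subsection{Attracting components of holomorphic automorphisms}

Weickert \cite{We} found basins biholomorphic to $\C^2$ for maps tangent to the identity. Vivas \cite{V} found such basins along a degenerate characteristic direction, and Proposition \ref{clock} below is of the same kind. Stens\o nes and Vivas \cite{SV} constructed basins that are not simply connected. Bracci, Raissy and Stens\o nes \cite{BRS} obtained attracting components biholomorphic to $\C\times(\C^*)^{d-1}$, and Reppekus \cite{Rep} obtained cycles of them. The recent flower theorem of Morvan \cite{Mo} also leads to products of copies of $\C$ and $\C^*$.

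The germs in Theorem \ref{milnor} are modelled on dicritical germs, whose local petals were studied in \cite{Br,ABT}. Runge embeddings of $\C\times M$ were constructed without dynamics by Forstneri\v c and Wold \cite{FW}. The use of Liouville rotations to build skew products with prescribed behavior goes back to Furstenberg \cite{Fu} and to Anosov and Katok \cite{AK}.

We do not know whether the factor $\C^4$ is optimal, nor whether an attracting component can be Kobayashi hyperbolic. The classification in a fixed dimension also remains open.

\subsection{Outline of the paper}

Section \ref{prelim} contains the estimate for rotating sums. In Section \ref{coord} we construct Fatou coordinates and a basin in $\C^2$ with logarithmically slow orbits. Theorem \ref{main} is proved in Section \ref{component}. In Section \ref{examples} we prove Corollary \ref{cor} and Theorem \ref{milnor}.

\section{Preliminaries}\label{prelim}

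For an automorphism $F$ of $\C^d$ fixing the origin, let $\A(F)$ be the open set of points having a neighborhood on which $F^{\circ n}\to0$ uniformly. We write $a_n\sim b_n$ if $a_n/b_n\to1$.

The second assertion of the next lemma is due to Ueda \cite{U}. We include the short proof.

\begin{lemma}\label{runge}
Every connected component $\Omega$ of $\A(F)$ is a Fatou component of $F$, and is Runge.
\end{lemma}

\begin{proof}
On the Fatou component containing $\Omega$, every limit of iterates vanishes on an open set, hence identically. So this Fatou component lies in $\A(F)$ and equals $\Omega$.

Let $K\subset\Omega$ be compact, and let $B$ be a closed ball about $0$ with $K+B\subset\Omega$. The iterates tend to $0$ uniformly on the polynomial hull of $K+B$, which contains $\widehat K+B$. Thus $\widehat K\subset\A(F)$, and $\widehat K\cap\Omega$ and $\widehat K\setminus\Omega$ are disjoint compact sets. By the Oka--Weil theorem some polynomial is close to $0$ on the first and close to $1$ on the second. Since $K$ lies in the first, the second is empty.
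\end{proof}

If $|\omega|=1$ and $\omega\neq1$, summation by parts gives
\begin{equation}\label{abel}
\Big|\sum_{k=l}^{n-1}\omega^k\beta_k\Big|\leq\frac{2}{|\omega-1|}\Big(\sup_{k\geq l}|\beta_k|+\sum_{k\geq l}|\beta_{k+1}-\beta_k|\Big).
\end{equation}
This is the estimate behind \cite[Lemma 2.2]{BBP}. For logarithmically decaying terms it is sharp, in the following sense.

\begin{lemma}\label{sums}
Let $N\geq1$. Let $B$ and $\beta_n$, $n\geq0$, be uniformly bounded functions on a set $L$ such that, uniformly on $L$,
\begin{equation}\label{slow}
\beta_n=\frac{B+o(1)}{(\log n)^N},\qquad \beta_{n+1}-\beta_n=\frac{-NB+o(1)}{n(\log n)^{N+1}}.
\end{equation}
For an integer $T$ and $\theta\in[1/T,2/T]$ put
\[
W_n=\frac{(\log T)^{N+1}}{T}\sum_{k=0}^{n-1}e^{ik\theta}\beta_k.
\]
Given $\varepsilon>0$, the following hold on $L$ for all sufficiently large $T$ and all such $\theta$:
\begin{enumerate}
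\item $|W_n|\leq\varepsilon$ for $n\leq\sqrt T$;
\item $|W_n|\leq(7|B|+\varepsilon)\log T$ for all $n$;
\item $|W_T|\geq(|B|/2-\varepsilon)\log T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\leq\sqrt T$ we have $W_n=O\big((\log T)^{N+1}/\sqrt T\big)$, which gives (1).

For $T(\log T)^{-N-1}\leq k\leq T$ we have $\log k\sim\log T$, so $\beta_k(\log T)^N=B+o(1)$. The smaller indices $k$ contribute $O(T(\log T)^{-N-1})$ to the sum. Therefore, uniformly for $n\leq T$,
\begin{equation}\label{early}
W_n=\Big(\frac BT\sum_{k=0}^{n-1}e^{ik\theta}+o(1)\Big)\log T .
\end{equation}
Since $T\theta/2\in[1/2,1]$,
\[
\Big|\sum_{k=0}^{T-1}e^{ik\theta}\Big|=\frac{\sin(T\theta/2)}{\sin(\theta/2)}\geq T\sin1>\frac T2,
\]
and (3) follows.

By \eqref{slow}, both $\sup_{k\geq T}|\beta_k|$ and $\sum_{k\geq T}|\beta_{k+1}-\beta_k|$ are at most $(|B|+o(1))(\log T)^{-N}$. Also $2/|e^{i\theta}-1|\leq3T$. Hence \eqref{abel} gives
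\[
|W_n-W_T|\leq(6|B|+o(1))\log T\qquad(n>T).
\]
Together with \eqref{early}, this proves (2).
\end{proof}

\section{Fatou coordinates}\label{coord}

For $R>0$ let $S_R=\{t\in\C:\re t>R+|\im t|\}$. The next lemma puts the scheme of \cite[Section 4]{BBP} in a form where the limit curve is replaced by a manifold.

\begin{lemma}\label{cylinder}
Let $F$ be an automorphism of $\C^d$ fixing $0$. Let $M\subset\C^k$ be a connected closed complex submanifold of dimension $d-1$, let $V\subset\C\times M$ be open, and let $\iota:V\to\C^d$ be univalent. Suppose that for each compact $K\subset M$ there is an $R$ such that $S_R\times K\subset V$, the map $g=\iota^{-1}\circ F\circ\iota$ is defined on $S_R\times K$, and
\[
\iota(t,\xi)\to0,\qquad g(t,\xi)=(t+1,\xi)+O(|t|^{-3/2})
\]
uniformly on this set as $t\to\infty$.

Let $\Omega$ be the set of points whose forward orbit meets $\iota(S_R\times K)$ for some compact $K$ and arbitrarily large $R$. Then $\Omega$ is open and $F(\Omega)=\Omega\subset\A(F)$. For $q\in\Omega$ and large $n$ we can write $F^{\circ n}(q)=\iota(t_n,\xi_n)$, and $(t_n-n,\xi_n)$ converges locally uniformly to a biholomorphism $\Phi:\Omega\to\C\times M$.
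\end{lemma}

\begin{proof}
Given $K$, let $K'=\{\xi\in M:\dist(\xi,K)\leq1\}$. If $R$ is large, induction shows that $g^{\circ n}$ maps $S_R\times K$ into $S_{R+n/2}\times K'$, because the errors add up to at most
\[
C\sum_{n\geq0}(R+n/2)^{-3/2}=O(R^{-1/2}).
\]
So $\varphi=\lim\,(g^{\circ n}-(n,0))$ exists uniformly on $S_R\times K$, and there $\varphi=\mathrm{id}+O(R^{-1/2})$. Applying this to compact neighborhoods in $M$ proves every assertion except that $\Phi$ is bijective. It also shows that $\Phi\circ\iota=\varphi$ on $S_R\times K$ and that $\Phi\circ F=\Phi+(1,0)$.

Put $\varphi_n(t,\xi)=\varphi(t+n,\xi)-(n,0)$. On any compact subset of $\C\times M$ these maps are defined for large $n$, and they converge uniformly to the identity. Hence, given a compact $L\subset\C\times M$ and a compact neighborhood $L'$ of it, for large $n$ the map $\varphi_n$ is injective on $L$ and $\varphi_n(L')\supset L$. Since
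\[
\Phi\big(F^{\circ(-n)}(\iota(t+n,\xi))\big)=\varphi_n(t,\xi),
\]
the map $\Phi$ is onto. If $\Phi(q)=\Phi(q')$, then $(t_n-n,\xi_n)$ and $(t'_n-n,\xi'_n)$ lie in a fixed compact set and have the same image under $\varphi_n$. They coincide for large $n$, so $q=q'$.
\end{proof}

We now consider automorphisms of $\C^2$ of the form
\begin{equation}\label{form}
f(z,y)=\big(z-a(y)z^2+O(z^3),\ y-b(y)z+O(z^2)\big),
\end{equation}
where $a(0)=1$, $b(y)=y^2+O(y^3)$, and the error terms are locally uniform in $y$. Such maps exist. Apply successively
\[
(z,w+z),\quad(ze^w,w),\quad(z,w-z),\quad(ze^{-w},w),\quad(z,we^z).
\]
The result is the example of \cite[Section 5]{BBP} with $\lambda=1$, namely
\[
\big(z+e^wz^2+O(z^3),\ w-(e^w-1-w)z+O(z^2)\big).
\]
Replacing $(z,w)$ by $(-z,-2y)$ gives \eqref{form} with $a(y)=e^{-2y}$ and $b(y)=(e^{-2y}-1+2y)/2$. We write $(z_n,y_n)=f^{\circ n}(z,y)$.

\begin{proposition}\label{clock}
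Let $f$ be an automorphism of the form \eqref{form}. Then $\Omega_0:=\A(f)$ is biholomorphic to $\C^2$ and does not meet $\{z=0\}$. Locally uniformly on $\Omega_0$,
\begin{equation}\label{rates}
z_n\sim\frac1n,\qquad y_n\sim\frac1{\log n}.
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\sl Step 1: There is a domain $\Omega\subset\A(f)$, biholomorphic to $\C^2$, on which \eqref{rates} holds.}

Put $u=1/z$. For large $u$ and small $y$,
\[
u_1=u+a(y)+\frac{\tilde a(y)}u+O(u^{-2}),\qquad y_1=y-\frac{b(y)}u+\frac{\tilde b(y)}{u^2}+O(u^{-3}),
\]
with $\tilde a,\tilde b$ holomorphic. Let $s(y)$ be a primitive of $-a/b$ on the disc $\{\re(1/y)>r\}$. As a function of $1/y$, it has derivative $y^2a/b=1+O(y)$. So for large $r$ it is univalent, $s(y)\sim1/y$, and its image contains all large $s$ with $|\arg s|\leq\pi/3$. We denote its inverse by $y(s)$.

Set $\sigma=s(y)-\log u$. Then $(u,\sigma)$ are coordinates on each region where $\sigma$ is bounded, $\re u>0$ and $|u|$ is large enough. In such a region $s$ lies in a horizontal half-strip, and $1/y\sim\log u$.

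Write $O^*(u^{-2})$ for a term bounded by $C|u|^{-2}(\log|u|)^C$. Whenever $\re u>0$ and $1/y\sim\log u$, Taylor's formula shows that $s(y_1)-s(y)$ and $\log u_1-\log u$ both equal $a(y)/u+O^*(u^{-2})$. Hence
\begin{equation}\label{sigma}
\sigma\circ f=\sigma+O^*(u^{-2}).
\end{equation}

Fix a large real $s_0$ and define
\[
H=e^{-s}\int_{s_0}^s\frac{e^\tau}{a(y(\tau))}\,d\tau .
\]
Then $H\to1$ as $s\to\infty$ in any horizontal half-strip. As a function of $y$ it satisfies $aH-bH'=1$. Let $J(y)$ be a solution of
\[
bJ'=\tilde aH+(\tilde b-ab)H'+\tfrac12b^2H''.
\]
By the Cauchy estimates in $s$, the functions $H$ and $J$ and their derivatives in $y$ are bounded on half-strips by powers of $|s|$.

Put $t=uH(y)+J(y)$. For bounded $\sigma$, Taylor's formula gives
\begin{align*}
t\circ f-t&=aH-bH'+\frac{\tilde aH+(\tilde b-ab)H'+\frac12b^2H''-bJ'}{u}+O^*(u^{-2})\\
&=1+O^*(u^{-2}).
\end{align*}
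Moreover $t/u\to1$, and so $\partial t/\partial u\to1$ for $|\arg u|\leq\pi/3$, uniformly for bounded $\sigma$.

It follows that there are increasing numbers $R_\rho$, $\rho=1,2,\dots$, with the following property. For $|\sigma|<\rho$, the function $t(\cdot,\sigma)$ is univalent on the convex set $\{\re u>R_\rho,\ |\arg u|<\pi/3\}$, and by Rouch\'e's theorem its image contains a sector $S_R$ depending only on $\rho$. These convex sets are nested, so $(t,\sigma)$ is injective on the union over $\rho$ of the corresponding regions.

The inverse $\iota$ of $(t,\sigma)$ satisfies the hypotheses of Lemma \ref{cylinder} with $M=\C$. We obtain $\Omega\cong\C^2$, on which $u_n\sim t_n\sim n$ and $1/y_n\sim\log u_n$ locally uniformly.

\smallskip
\noindent{\sl Step 2: $\Omega=\A(f)$.}

The line $\{z=0\}$ consists of fixed points, so it does not meet $\A(f)$. Let $q\in\A(f)$. Along its orbit $z_n\neq0$ and $u_{n+1}-u_n\to1$. Hence $z_n\sim1/n$ and
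\[
y_{n+1}=y_n-\frac{1+o(1)}n\,y_n^2+O(n^{-2}).
\]

Suppose that $|y_n|\geq n^{-1/3}$ for some sufficiently large $n$. Then
\[
\frac1{y_{n+1}}=\frac1{y_n}+\frac{1+o(1)}n,
\]
and so $|1/y_{n+1}|\leq n^{1/3}+2/n\leq(n+1)^{1/3}$. By induction the same holds at all later times, and $1/y_n\sim\log n$. Now \eqref{sigma} shows that $\sigma$ converges along the orbit. Since $t_n\sim u_n\sim n$, we get $q\in\Omega$.

Otherwise $|y_n|<n^{-1/3}$ for all large $n$, and
\[
Df(z_n,y_n)=\begin{pmatrix}1-\frac{2+o(1)}n&O(n^{-2})\\ O(n^{-2/3})&1+O(n^{-4/3})\end{pmatrix}.
\]
For large $n$ this matrix maps the cone $\{|\delta z|\leq n^{-1/2}|\delta y|\}$ into the cone $\{|\delta z|\leq(n+1)^{-1/2}|\delta y|\}$. On the first cone it multiplies $\delta y$ by $1+O(n^{-7/6})$. So some tangent vector at $q$ has images bounded away from zero. This contradicts $Df^{\circ n}(q)\to0$, which follows from the Cauchy estimates.
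\end{proof}

From now on $f$ and $\Omega_0$ are fixed. On $\Omega_0$ let
\[
E_n=\exp\Big(-\sum_{k=0}^{n-1}z_ky_k\Big).
\]
By \eqref{form} and \eqref{rates}, locally uniformly,
\[
\frac{y_{n+1}}{y_n}=e^{-z_ny_n}\Big(1+O\Big(\frac1{n(\log n)^2}\Big)\Big).
\]
The error terms are summable. Thus $E_n/y_n$ converges locally uniformly to a nowhere vanishing holomorphic function $\kappa$ on $\Omega_0$, and $\kappa\circ f=e^{zy}\kappa$.

Let $X=\Omega_0\times\C^m\times\C$, with coordinates $(z,y,x,\zeta)$, and put
\[
\xi=\kappa x,\qquad\eta=\kappa\zeta,\qquad v_n=(y_n,E_nx,E_n\zeta),\qquad v=(1,\xi,\eta).
\]
Note that $(z,y,\xi,\eta)$ are also global coordinates on $X$.

\begin{lemma}\label{hom}
Let $G$ be a homogeneous polynomial of degree $N\geq1$ on $\C^{m+2}$. Then $\beta_n=G(v_n)$ and $B=G(v)$ satisfy the hypotheses of Lemma \ref{sums} on every compact subset of $X$. In particular $\sum_n|\beta_{n+1}-\beta_n|$ is locally bounded.
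\end{lemma}

\begin{proof}
We have $y_{n+1}-y_n\sim-z_ny_n^2$ and $E_{n+1}-E_n\sim-z_ny_nE_n$. Hence, locally uniformly,
\[
v_n=\frac{v+o(1)}{\log n},\qquad v_{n+1}-v_n=\frac{-v+o(1)}{n(\log n)^2}.
\]
The first part of \eqref{slow} follows by homogeneity. On the segment from $v_n$ to $v_{n+1}$ we have $dG=(\log n)^{1-N}(dG_v+o(1))$. The second part then follows from Euler's identity $dG_v(v)=NG(v)$.
\end{proof}

\section{Attracting Fatou component}\label{component}

Given $\lambda$ with $|\lambda|=1$ and an entire function $h$ on $\C^{m+2}$, define
\begin{equation}\label{F}
F(z,y,x,\zeta,w)=\Big(f(z,y),\ e^{-zy}x,\ \lambda e^{-zy}\zeta,\ e^{-z+h(y,x,\zeta)}w\Big).
\end{equation}
This is an automorphism of $\C^{m+4}$ fixing the origin, and $\xi\circ F=\xi$ on $X\times\C$. Along an orbit in $X\times\C$,
\[
x_n=E_nx\to0,\qquad\zeta_n=\lambda^nE_n\zeta\to0
\]
locally uniformly. By \eqref{rates},
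\begin{equation}\label{wn}
w_n=w\exp\big(-(1+o(1))\log n+W_n\big),\qquad W_n:=\sum_{k=0}^{n-1}h(y_k,x_k,\zeta_k),
\end{equation}
with $o(1)$ locally uniform on $X$.

\begin{proposition}\label{cut}
Let $D\subset\C^m$ be a Runge domain. There exist $\lambda$ and $h$ such that
\[
\Omega=\{(z,y,x,\zeta,w)\in X\times\C:\ \xi\in D\}
\]
is a connected component of $\A(F)$.
\end{proposition}

\begin{proof}
If $D=\C^m$, take $h=0$. Assume from now on that $\partial D\neq\emptyset$. We first choose $\lambda$ and $h$. We then show that $W_n$ is negligible in \eqref{wn} over $D$, and that it is not negligible near any point of $\partial D$.

\smallskip
\noindent{\sl Step 1: Choice of $\lambda$ and $h$.}

Let $(L_j)$ be an increasing exhaustion of $X$ by compact sets, and let $(K_j)$ be an increasing exhaustion of $D$ by polynomially convex compact sets. Let $(e_j)$ be a sequence in $\partial D$ whose values are dense in $\partial D$, with each value taken infinitely often.

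We construct nested closed arcs $I_j$ of the unit circle, starting from any closed arc $I_0$ and from $T_0=2$. At stage $j\geq1$ choose a root of unity $\lambda_j$ in the interior of $I_{j-1}$, and let $p_j$ be its order. Since $e_j\notin K_j=\widehat{K_j}$, there is a polynomial of modulus less than $1$ on $K_j$ and greater than $1$ at $e_j$. A high power $g_j$ of it satisfies
\begin{equation}\label{gj}
\sup_{K_j}|g_j|\leq2^{-j}j^{-p_j},\qquad|g_j(e_j)|\geq j^{p_j+1}.
\end{equation}
Let $d_j=\deg g_j$ and
\[
G_j(y,x,\zeta)=\zeta^{p_j}y^{d_j}g_j(x/y).
\]
This is a homogeneous polynomial of degree $N_j=p_j+d_j$, and
\[
B_j:=G_j(v)=\eta^{p_j}g_j(\xi).
\]

For an integer $T_j$, to be chosen, put
\begin{gather*}
c_j=\frac{(\log T_j)^{N_j+1}}{T_j},\qquad I_j=\big\{\lambda_je^{i\theta/p_j}:1/T_j\leq\theta\leq2/T_j\big\},\\
W_{j,n}=c_j\sum_{k=0}^{n-1}\lambda^{kp_j}G_j(v_k).
\end{gather*}
We take $T_j$ so large that:
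\begin{enumerate}
\item[(a)] $I_j\subset I_{j-1}$ and $T_j\geq T_{j-1}^2$;
\item[(b)] $|c_jG_j|\leq2^{-j}$ on the ball of radius $j$ about the origin of $\C^{m+2}$;
\item[(c)] for all $\lambda\in I_j$, the sums $W_{j,n}$ satisfy the conclusions of Lemma \ref{sums} on $L_j$, with $T=T_j$, $B=B_j$ and $\varepsilon=2^{-j}$;
\item[(d)] $\sum_{l<j}|W_{l,n}|\leq\log T_j$ on $L_j$, for all $n$ and all $\lambda\in I_{j-1}$.
\end{enumerate}
Conditions (a) and (b) hold for all large $T_j$. So does (c), by Lemmas \ref{sums} and \ref{hom}, because $\lambda^{p_j}=e^{i\theta}$ on $I_j$. For $l<j$, the number $\lambda^{p_l}$ stays away from $1$ on $I_{j-1}\subset I_l$. By \eqref{abel} and Lemma \ref{hom}, the left side of (d) is therefore bounded by a constant that does not involve $T_j$. So (d) can be achieved as well.

Let $\lambda\in\bigcap_jI_j$ and $h=\sum_jc_jG_j$. By (b), $h$ is entire. Since $G_j(y_k,x_k,\zeta_k)=\lambda^{kp_j}G_j(v_k)$, we have
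\[
W_n=\sum_{j\geq1}W_{j,n}.
\]

\smallskip
\noindent{\sl Step 2: $W_n/\log n\to0$ locally uniformly on $\{\xi\in D\}$. Hence $\Omega\subset\A(F)$.}

Let $L\subset X$ be compact with $\xi(L)\subset D$. For all large $j$ we have $L\subset L_j$, $\xi(L)\subset K_j$, and $|\eta|\leq j$ on $L$. Then $|B_j|\leq2^{-j}$ on $L$ by \eqref{gj}.

Fix such a $j$, and let $n\geq3$. If $n\leq\sqrt{T_j}$, then $|W_{j,n}|\leq2^{-j}$ by (c). If $n>\sqrt{T_j}$, then (c) gives $|W_{j,n}|\leq8\cdot2^{-j}\log T_j$. In both cases
\[
|W_{j,n}|\leq16\cdot2^{-j}\log n\quad\text{on }L.
\]
On the other hand, for each fixed $j$ the sequence $(W_{j,n})_n$ is bounded on $L$, by \eqref{abel}. So for every large $j_0$,
\[
\limsup_{n\to\infty}\ \sup_L\frac{|W_n|}{\log n}\leq16\sum_{j\geq j_0}2^{-j}.
\]
Letting $j_0\to\infty$ proves the claim. By \eqref{wn}, $w_n\to0$ locally uniformly on $\Omega$.

\smallskip
\noindent{\sl Step 3: No point of $\partial\Omega$ belongs to $\A(F)$.}

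Suppose that $q\in\partial\Omega\cap\A(F)$. The first two coordinates of $q$ lie in $\A(f)=\Omega_0$. So $q\in X\times\C$ and $\xi(q)\in\partial D$.

Choose a neighborhood $U\times U'$ of $q$, with $U$ connected and relatively compact in $X$, on which $F^{\circ n}\to0$ uniformly. Applying \eqref{wn} with a fixed non-zero $w\in U'$, we find that $\re W_n\leq2\log n$ on $U$ for large $n$. The functions $W_n/\log n$ thus omit a half-plane and form a normal family on $U$. By Step 2 they tend to zero on the non-empty open set $U\cap\{\xi\in D\}$. Hence
\begin{equation}\label{small}
W_n/\log n\to0\quad\text{on all of }U.
\end{equation}

Since $(z,y,\xi,\eta)$ are coordinates on $X$, there is a point of $U$ at which $\eta\neq0$ and $\xi=e_j$ for infinitely many $j$. For all large $j$ of this kind, the point lies in $L_j$ and $|\eta|\geq1/j$. Then $|B_j|\geq j$ at this point, by \eqref{gj}.

We evaluate the sums at time $n=T_j$. By (c),
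\[
|W_{j,T_j}|\geq(j/2-1)\log T_j.
\]
By (d), the terms with $l<j$ contribute at most $\log T_j$. For $l>j$ we have $T_j\leq\sqrt{T_l}$ by (a), so $|W_{l,T_j}|\leq2^{-l}$ by (c). Altogether
\[
|W_{T_j}|\geq(j/2-2)\log T_j-1
\]
for infinitely many $j$. This contradicts \eqref{small}.

The set $\Omega$ is open and connected. By Steps 2 and 3 it is contained in $\A(F)$ and relatively closed there, so it is a component of $\A(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{runge}, the domain $\Omega$ of Proposition \ref{cut} is a Fatou component of $F$. It is invariant because $f(\Omega_0)=\Omega_0$ and $\xi\circ F=\xi$. Its orbits converge to the origin, which is not in $\Omega$ because $z\neq0$ on $\Omega_0$. Finally, $(z,y,\xi,\eta,w)$ maps $\Omega$ biholomorphically onto $\Omega_0\times D\times\C^2$, and $\Omega_0\cong\C^2$ by Proposition \ref{clock}.
\end{proof}

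\section{Examples}\label{examples}

\begin{proof}[Proof of Corollary \ref{cor}]
An attracting component with limit point $0$ is a component of $\A(F)$. So part (1) follows from Lemma \ref{runge} and Theorem \ref{main}.

Let $U\subsetneq\R^m$ be a domain, and put
\[
D=\{x+iy\in\C^m:|y|<\dist(x,\R^m\setminus U)\}.
\]
This domain deformation retracts onto $U$. For $c\in\R^m$, the polynomial $Q_c(\xi)=\sum_k(\xi_k-c_k)^2$ has real part $|x-c|^2-|y|^2$ at $\xi=x+iy$. If $K\subset D$ is compact, there is an $\varepsilon>0$ such that $\re Q_c\geq\varepsilon$ on $K$ for all $c\notin U$. The same inequalities hold on $\widehat K$, as one sees by considering $e^{-Q_c}$. Hence $\widehat K\subset D$, and $D$ is Runge. By Theorem \ref{main}, $U$ is homotopy equivalent to an attracting component in $\C^{m+4}$.

A countable finite dimensional CW complex is homotopy equivalent to a locally finite polyhedron of some finite dimension $k$ \cite{Wh}. Such a polyhedron embeds as a closed subpolyhedron of $\R^{2k+1}$, where it is a deformation retract of an open neighborhood. Conversely, every domain in $\C^d$ has the homotopy type of a countable finite dimensional complex. This proves (2).

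For (3), realize the group as the fundamental group of a countable $2$-complex. Replace this complex by a locally finite polyhedron as above, and embed the $2$-skeleton of the polyhedron in $\R^5$.
\end{proof}

We turn to Theorem \ref{milnor}. Normalize the weights $r_1,\dots,r_d>0$ so that
\[
P(t^r\cdot x)=tP(x),\qquad t^r\cdot x:=(t^{r_1}x_1,\dots,t^{r_d}x_d),
\]
for $\re t>0$, using principal branches. By Euler's identity the hypersurface $\{P=1\}$ is smooth. Let $\alpha=\min r_i$ and $\beta=\max r_i$, and fix an integer $N$ with $\gamma:=\alpha N/2\geq\beta+6$.

Every invertible jet at the origin of $\C^d$, $d\geq2$, is the jet of an automorphism \cite{Fo,We}. So there is an automorphism $F$ with
\begin{equation}\label{model}
F(x)=(1+P(x))^{-r}\cdot x+O(|x|^N).
\end{equation}
Since $DF(0)$ is the identity, $0\notin\A(F)$.

\begin{proof}[Proof of Theorem \ref{milnor}]
\noindent{\sl Step 1: A domain biholomorphic to $\C\times M$.}

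The map $\iota(t,\xi)=t^{-r}\cdot\xi$ is univalent on $\{\re t>0\}\times M$. Its inverse is given by $t=1/P(x)$ and $\xi=t^r\cdot x$. The first term of \eqref{model} sends $\iota(t,\xi)$ to $\iota(t+1,\xi)$. For bounded $\xi$, the error term is $O(|t|^{-2\gamma})$. It changes $t$ by $O(|t|^{2-2\gamma})$ and $\xi$ by $O(|t|^{\beta+1-2\gamma})$.

So Lemma \ref{cylinder} gives an invariant domain $\Omega_M\subset\A(F)$ biholomorphic to $\C\times M$, and $F^{\circ n}=O(n^{-\alpha})$ on its compact subsets. Different components $M$ give disjoint domains.

\smallskip
\noindent{\sl Step 2: If $q\neq0$ and $F^{\circ n}(q)=O(n^{-\alpha/2})$, then $q\in\Omega_{M'}$ for some component $M'$ of $\{P=1\}$.}

Write $x^{(n)}=F^{\circ n}(q)$ and $P_n=P(x^{(n)})$. Suppose that $|P_n|<n^{-2}$ for all large $n$. Then \eqref{model} gives
\[
|x^{(n+1)}-x^{(n)}|\leq C\big(n^{-2}+n^{-\alpha(N-1)/2}\big)|x^{(n)}|.
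\]
The coefficients are summable and $x^{(n)}\neq0$. So $x^{(n)}$ cannot tend to zero, which is a contradiction.

Hence $|P_n|\geq n^{-2}$ for some arbitrarily large $n$. From
\[
P_{n+1}=\frac{P_n}{1+P_n}+O(n^{-\gamma})
\]
we see that $t_n=1/P_n$ then satisfies $t_{n+1}=t_n+1+O(n^{4-\gamma})$. In particular $|t_{n+1}|\leq(n+1)^2$. By induction this continues at all later times, and so $t_n-n$ converges. The points $\xi_n=t_n^r\cdot x^{(n)}$ lie in $\{P=1\}$ and satisfy
\[
\xi_{n+1}-\xi_n=O(n^{3-\gamma})|\xi_n|+O(n^{\beta-\gamma}).
\]
They therefore converge to a point of some component $M'$, and $q\in\Omega_{M'}$.

\smallskip
\noindent{\sl Step 3: $\Omega_M$ is a component of $\A(F)$.}

Otherwise $\partial\Omega_M$ meets $\A(F)$. Take $c\in\Omega_M$ close to a point of this intersection. Let $\rho=\dist(c,\partial\Omega_M)$, and choose $q\in\partial\Omega_M$ with $|q-c|=\rho$. If $c$ is close enough, the closed ball of radius $2\rho$ about $c$ lies in $\A(F)$, so the iterates are bounded on it. On the closed ball of radius $\rho/2$ about $c$ they are $O(n^{-\alpha})$.

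The three circles theorem on the complex line through $c$ and $q$ gives $F^{\circ n}(q)=O(n^{-\alpha/2})$. Also $q\neq0$, since $q\in\A(F)$. By Step 2, $q$ lies in one of the disjoint open sets $\Omega_{M'}$. This is impossible for a point of $\partial\Omega_M$.

By Lemma \ref{runge}, $\Omega_M$ is an attracting Fatou component. It is non-recurrent because $0\notin\A(F)$.
\end{proof}

\end{document}
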